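\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\tf}{\widetilde{f}}
\newcommand{\tPi}{\widetilde{\Pi}}
\newcommand{\Ghat}{\widehat{\mathbf{G}}}
\newcommand{\Hhat}{\widehat{\mathbf{H}}}
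\newcommand{\Lhat}{\widehat{\mathbf{L}}}
\newcommand{\Mhat}{\widehat{\mathbf{M}}}
\newcommand{\That}{\widehat{\mathbf{T}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Arthur's multiplicity formula for CM parameters of $E_6$ and $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arthur's multiplicity formula for the cusp forms of regular weight on
adjoint groups of type $E_6$ and $E_7$ which are attached to Hecke characters
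of a CM field and are generic at the finite places. Under a hypothesis on the
ramification, we determine the whole near equivalence class in the given
weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Labesse and Langlands \cite{LL} computed the multiplicities of the cusp forms
on $\mathbf{SL}_2$ which come from Hecke characters of a quadratic extension.
Their formula led to the conjectures of Kottwitz \cite{Kot84} and Arthur
\cite{Art89b} on the discrete spectrum of an arbitrary reductive group. These
have been proved for quasi-split symplectic and orthogonal groups in
\cite{Art13}, and for $\mathbf{GSp}_4$ by Gee and Ta\"ibi \cite{GT}. Both
proofs realise the group as a twisted endoscopic group of a product of general
linear groups, where multiplicity one is known. The stable trace formula of the
group alone is not enough, because it does not determine its own stable term.
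Groups of type $E_6$ and $E_7$ have no such relation to general linear groups,
and we know of no family of tempered cusp forms on them whose multiplicities
have been determined.

In this paper we determine them for the analogue of the family of Labesse and
Langlands. Let $K/F$ be a CM extension, and let $\varphi$ be a parameter of
regular weight for an adjoint group of type $E_6$ or $E_7$ over $F$ which is
induced from Hecke characters of $K$. We show that $\varphi$ gives rise to
exactly one generic representation $\pi_f$ of the group of finite adelic
points. For each member $\pi_\infty$ of the Archimedean packet, on any inner
form which is quasi-split at the finite places, the multiplicity of
$\pi_\infty\otimes\pi_f$ is the number $0$ or $1$ predicted by Arthur
(Theorem~\ref{thm:main}). There is no condition on the ramification of $K$ or
of $\varphi$. Under such a condition, we show that no other finite part in the
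near equivalence class occurs with these $\pi_\infty$
(Theorem~\ref{thm:complete}). The inner forms covered include the definite
ones, and those which define the exceptional Shimura varieties.

We use neither a transfer to a general linear group nor a $p$-adic local
Langlands correspondence. The proof has three ingredients:
\begin{itemize}
\item Eisenstein series on $E_8$, whose poles show that no cusp form over $K$
has the Satake parameters of $\varphi|_{W_K}$;
\item the twisted trace formula for $K/F$, which then bounds the stable term
over $F$ by an Eisenstein term over $K$;
\item the positivity of all stable terms on a suitable class of test functions,
which makes the multiplicity a positive definite function of $\pi_\infty$.
\end{itemize}

The paper is arranged as follows. Section~\ref{sec:statement} contains the
statements. In Section~\ref{sec:local} we construct positive $p$-adic test
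functions which detect generic representations and are preserved by endoscopic
transfer. In Section~\ref{sec:STF} we insert them in the stable trace formula
and obtain a lower bound for the multiplicities. Section~\ref{sec:toral} rules
out cusp forms over $K$, and Section~\ref{sec:BC} deduces an upper bound. The
two bounds are compared in Section~\ref{sec:mult}. Positive definiteness
allows us to do this without computing any coefficient of ordinary endoscopy.

Our results fall well short of a classification of the discrete spectrum of
these groups. They concern one family of parameters, and for general
ramification they do not give the multiplicities of the members which are not
generic at some finite place. They say nothing about $E_8$, which is not a
proper Levi subgroup of a simple group. They rely on the stabilisation of the
trace formula \cite{Art03,MW16}, whose last missing ingredient, the weighted
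fundamental lemma, is supplied by \cite{HD}.

Several of the ideas have earlier sources. Dihedral forms are matched with
Eisenstein terms in Langlands' base change for $\mathbf{GL}_2$ \cite{Lan80}, and
Labesse \cite{Lab11} uses CM base change to compute multiplicities for unitary
groups. There the cusp forms over $K$ are ruled out by the theorem of Jacquet
and Shalika, for which Section~\ref{sec:toral} is our substitute. The criterion
for poles that we use is familiar from the work of Kim \cite{Kim}. Arthur uses
positivity to prevent cancellation between endoscopic terms
\cite[\S3.5]{Art13}, and his argument has been generalised by Gan, Shin and
Takanashi \cite{GST}. The use of regular nilpotent germs to follow generic
representations through endoscopic transfer is due to Shahidi \cite{Sha}, Konno
\cite{Kon} and Varma \cite{Var17}.

Among exceptional groups, much more is known for $G_2$, by means of theta
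correspondences and triality: see \cite{GGJ,BHLS} for non-tempered parameters,
and \cite{Tak,GST}. For the definite group of type $F_4$, Shan \cite{Shan}
works out the consequences of Arthur's conjecture in level one.

\subsection{Notation and conventions}

Throughout, $F$ is a totally real field with absolute Galois group $\Gamma$,
and $K$ is a totally imaginary quadratic extension of $F$, with
$\Gal(K/F)=\{1,\sigma\}$. We fix a real place $v_0$ of $F$, and an embedding
$W_{F_v}\to W_F$ for each place $v$. The letter $V$ denotes a finite set of
finite places, and $F_V=\prod_{v\in V}F_v$.

Each quasi-split group over $F$ is given a global Whittaker datum. It is used
to define generic representations, to normalise transfer factors, and to choose
a hyperspecial subgroup at each unramified place, as in \cite[\S2.3]{GT}. If $X$
is a virtual representation of finite length of a quasi-split $p$-adic group,
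or of a finite product of such groups, then $\gen(X)$ is the number of its
generic constituents, counted with multiplicity.

For an adjoint group there is only one local Whittaker datum up to conjugacy.
We will also use that the unitary unramified principal series of an unramified
adjoint $p$-adic group are irreducible \cite{Li}.

\section{CM parameters and Arthur's conjecture}\label{sec:statement}

\subsection{CM parameters}

Let $\bH$ be a quasi-split connected reductive group over $F$, and let $\That$
be a maximal torus of $\Hhat$. Let $\varphi_v$ be a discrete parameter at a
real place, with $\varphi_v(z)=z^{\mu_v}\bar z^{\mu'_v}\in\That$ for
$z\in\C^\times$. We say that $\varphi_v$ has \emph{regular weight} if
$|\langle\alpha,\mu_v\rangle|\ge2$ for every root $\alpha$ of $\Hhat$.

Put $S_v=\pi_0(\Cent(\varphi_v,\Hhat))$, and let $\cS_v$ be the quotient of
$S_v$ by the image of $Z(\Hhat)^{\Gamma_v}$. The characters $\rho_v$ of the
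abelian group $S_v$ parametrise the discrete series $\pi_{\rho_v}$ with
parameter $\varphi_v$ of the pure inner forms of $\bH_{F_v}$, the trivial
character giving the generic one (\cite{She}, \cite[\S5.6]{Kal16}). The
restriction of $\rho_v$ to $Z(\Hhat)^{\Gamma_v}$ is the Kottwitz invariant of
the inner form.

\begin{defn}
Suppose that $\bH$ splits over $K$. A \emph{CM parameter} for $\bH$ is a
bounded $L$-homomorphism $\varphi:W_F\to{}^L\bH$ such that
$\varphi(W_K)\subset\That\times W_K$, and such that for $w\notin W_K$ the
element $\varphi(w)$ normalises $\That$ and sends each root to its negative. It
has \emph{regular weight} if $\varphi_v$ is discrete of regular weight for
every real $v$. We write $S_\varphi=\Cent(\varphi,\Hhat)$.
\end{defn}

In regular weight we have $S_\varphi\subset\That$.

\subsection{The main theorems}\label{subsec:main}

From now on $\bG$ is either the split adjoint group of type $E_7$, or the
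quasi-split adjoint group of outer type $E_6$ which splits over $K$. Let $r$ be
its rank, $W$ its absolute Weyl group, and $Z=Z(\Ghat)$. The group $Z^\Gamma$
has order $2$ for $E_7$ and is trivial for $E_6$.

We fix a CM parameter $\varphi$ of regular weight for $\bG$. Such parameters
are obtained from automorphic characters of the torus $\mathbf{U}(1)^r$
attached to $K/F$, by means of an embedding of its $L$-group in ${}^L\bG$. We
have
\[ S_\varphi=S_v=\That[2]\simeq(\Z/2\Z)^r \qquad (v\mid\infty). \]
Let $V_0$ be the set of finite places at which $K$ or $\varphi$ is ramified.

Call a character $\rho=\otimes_v\rho_v$ of $\prod_{v\mid\infty}S_v$
\emph{coherent} if it is trivial on the diagonal image of $Z^\Gamma$. By
\cite[Prop.~2.6]{Kot86} and the Hasse principle, a coherent $\rho$ determines
an inner form $\bG_\rho$ of $\bG$, trivial at all finite places, such that
$\pi_\rho=\otimes_v\pi_{\rho_v}$ is a representation of
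$\bG_\rho(F\otimes\R)$.

Consider the irreducible subrepresentations $\pi$ of the discrete spectrum of
$\bG_\rho$ with the following two properties:
\begin{itemize}
\item $\pi_\infty\simeq\pi_\rho$;
\item for almost all $v$, the parameter of $\pi_v$ and $\varphi_v$ have
conjugate restrictions to $W_{K_w}$, for $w\mid v$.
\end{itemize}
Write their sum as $\pi_\rho\otimes\cX(\rho)$, so that $\cX(\rho)$ is a
semisimple representation of $\bG(\A_{F,f})$. The second condition is weaker
than asking that $\pi_v$ have parameter $\varphi_v$ for almost all $v$.

\begin{thm}\label{thm:main}\leavevmode
\begin{enumerate}
\item For every coherent $\rho$, the representation $\cX(\rho)$ has finite
length, and its constituents are unramified outside $V_0$.
\item There is an irreducible representation $\pi_f(\varphi)$ of
$\bG(\A_{F,f})$, generic at every place and with parameter $\varphi_v$ at every
finite $v\notin V_0$, whose multiplicity in $\cX(\rho)$ is
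\[ \frac1{|S_\varphi|}\sum_{s\in S_\varphi}\prod_{v\mid\infty}\rho_v(s)
\in\{0,1\} \]
for every coherent $\rho$. No other constituent of any $\cX(\rho)$ is generic
at all finite places.
\end{enumerate}
\end{thm}

This is the formula of \cite{Kot84,Art89b}: the sign character of a tempered
parameter is trivial, and so is the character attached to a generic local
component.

\begin{thm}\label{thm:complete}
Suppose that every $v\in V_0$ splits in $K$, and that the principal series
$\pi_v$ of $\bG(F_v)$ with parameter $\varphi_v$ is irreducible for each such
$v$. For finite $v\notin V_0$ let $\pi_v$ be the unramified representation with
parameter $\varphi_v$. Then for every coherent $\rho$,
\[ \cX(\rho)\simeq\begin{cases}
\bigotimes'_{v\nmid\infty}\pi_v & \text{if }\rho|_{S_\varphi}=1,\\
0&\text{otherwise.}\end{cases} \]
\end{thm}

\begin{rem}
Suppose that $[F:\Q]$ is even and that the $\mu_v$ are all equal. If we choose
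the same member of the packet at each real place, then $\rho|_{S_\varphi}=1$.
So $\pi_f(\varphi)$ occurs exactly once in the algebraic modular forms of the
corresponding weight on the definite inner form. It also occurs exactly once
with the holomorphic discrete series of the Hermitian inner form.
\end{rem}

\section{Local test functions}\label{sec:local}

In this section $k$ is a finite extension of $\Q_p$. The spaces of automorphic
forms that we will meet are admissible, but are not known to have finite
length. We therefore need test functions whose traces are non-negative on all
representations at once.

\subsection{Kostant sequences}

Let $\bH$ be quasi-split over $k$, with Lie algebra $\fh$ and with $N$ positive
roots. Fix an invariant non-degenerate form on $\fh$ and an additive character
$\psi$, and so a Fourier transform. The character of an irreducible $\pi$ has a
local expansion $\sum_{\cO'}c_{\cO'}(\pi)\widehat\mu_{\cO'}$ over nilpotent
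orbits. The Whittaker datum determines a regular nilpotent orbit $\cO$ such
that, for the usual measure $\mu_\cO$,
\begin{equation}\label{eq:Rodier}
c_\cO(\pi)=\gen(\pi)
\end{equation}
(\cite{MW87}, and \cite{Var14} for $p=2$).

Let $\Omega\subset\fh(k)$ be the union of the $\bH(k)$-conjugates of a Kostant
section through a point of $\cO$. It is open, it is stable under multiplication
by squares, and its intersection with the nilpotent cone is $\cO$. The
Chevalley map $\Omega\to\fc(k)$, where $\fc=\fh/\!/\bH$, is a surjective
submersion whose fibres are the $\bH(k)$-orbits.

\begin{defn}
Let $g\in C_c^\infty(\Omega)$ be non-negative with $\mu_\cO(g)=1$, and put
$g_n(Y)=|p|^{2nN}g(p^{2n}Y)$. For large $n$ the support of $\widehat g_n$ is
small, and we define $f_n\in C_c^\infty(\bH(k))$ by
$f_n(\exp X)=\widehat g_n(-X)$, extended by zero. We call $(f_n)$ a
\emph{Kostant sequence}. A Kostant sequence on $\bH(F_V)$ is a tensor product
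of such sequences.
\end{defn}

\begin{lem}\label{lem:Kostant}
Let $(f_n)$ be a Kostant sequence.
\begin{enumerate}
\item There is an $n_0$ such that $\tr\pi(f_n)\ge0$ for all $n\ge n_0$ and all
admissible $\pi$.
\item If $\pi$ has finite length, then $\tr\pi(f_n)=\gen(\pi)$ for all large
$n$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g$ as a non-negative combination of characteristic functions of finitely
many cosets $Y_j+\Lambda^*$, where $\Lambda^*$ is the dual of a lattice
$\Lambda$. For large $n$, the Campbell--Hausdorff formula shows that
$J_n=\exp(p^{2n}\Lambda)$ is a group, and that
$\exp X\mapsto\psi(\langle p^{-2n}Y_j,X\rangle)$ is a character of $J_n$. Then
$f_n$ is a non-negative combination of the idempotents attached to characters
of $J_n$, which gives (1).

For large $n$ the local character expansion of $\pi$ is valid on $J_n$, so that
$\tr\pi(f_n)=\sum c_{\cO'}(\pi)\mu_{\cO'}(g_n)$. Only $\cO$ meets the support
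of $g_n$, and $\mu_\cO(g_n)=1$ by homogeneity. So (2) follows from
\eqref{eq:Rodier}.
\end{proof}

\subsection{Endoscopic transfer}

Let $\fe=(\bH',\cH,s,\xi)$ be an endoscopic datum for $\bH$. Choose a
$z$-extension $\bH'_1$ of $\bH'$ and an embedding
$\xi_1:\cH\to{}^L\bH'_1$. Transfers are functions on $\bH'_1(k)$ which
transform by a character under the kernel of $\bH'_1\to\bH'$. We say that a
compactly supported function is a transfer if its projection to this space is
one.

\begin{lem}\label{lem:transfer}
For every Kostant sequence $(f_n)$ on $\bH(k)$, there is a Kostant sequence
$(f_n^\fe)$ on $\bH'_1(k)$ such that $f_n^\fe$ is a transfer of $f_n$ for all
large $n$.
\end{lem}

\begin{proof}
For regular semisimple $Y\in\Omega$, the normalised orbital integral
$|D(Y)|^{1/2}O_Y(g)$ is the integral of $g$ along a fibre of
$\Omega\to\fc(k)$. Integration along the fibres maps the non-negative elements
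of $C_c^\infty(\Omega)$ onto the non-negative elements of
$C_c^\infty(\fc(k))$. If $u$ is the image of $g$, then $u(0)$ is a positive
multiple of $\mu_\cO(g)$.

The pull-back of $u$ along the finite morphism $\fc'\to\fc$ is non-negative,
locally constant, compactly supported, and positive at $0$. Up to a positive
scalar it therefore comes from a function $g'$ on $\fh'(k)$ which defines a
Kostant sequence. By \cite[Thm.~5.1]{Kot99}, the Lie algebra transfer factor,
without its discriminant term, is constant on $\Omega$. So $g$ transfers to a
non-zero multiple of $g'$, and by homogeneity $g_n$ transfers to the same
multiple of $g'_n$.

Transfer commutes with the Fourier transform up to a constant \cite{Wal,Ngo},
and near the identity it commutes with the exponential map. To pass to
$\bH'_1$, split its Lie algebra, and take the product of $g'$ with the
characteristic function of a lattice in the Lie algebra of the kernel. We obtain
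a Kostant sequence $(f_n^\fe)$ and a constant $\zeta$ such that $f_n$ transfers
to $\zeta f_n^\fe$ for large $n$.

By Lemma~\ref{lem:Kostant}, $\gen(\Theta)=\zeta\gen(\Theta')$ whenever $\Theta$
is the transfer of a stable virtual character $\Theta'$. For the Whittaker
normalisation of the transfer factors it is known that
$\gen(\Theta)=\gen(\Theta')$. This is the comparison of regular nilpotent
coefficients in \cite{Var17}, which follows \cite[\S9]{Sha}; the Weil constants
in it are matched with the normalising $\epsilon$-factor by
\cite[\S4]{Kal15}. Taking for $\Theta'$ a principal series, we get $\zeta=1$.
\end{proof}

\subsection{Base change near the identity}\label{subsec:localBC}

Let $\tG$ be the twisted space $(\Res_{K/F}\bG)\rtimes\sigma$. At any place $v$
we use the classical normalisation of base change \cite[Ch.~3]{Lab99}. Thus $f$
on $\bG(F_v)$ is a transfer of $\tf$ on $\tG(F_v)$ if the stable orbital
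integral of $f$ at the norm of $\delta$ is the stable orbital integral of $\tf$
at $\delta$, and those at elements which are not norms vanish. If the character
of a twisted representation $\tPi$ is the composite of a stable character
$\Theta$ with the norm, then $\tr\tPi(\tf)=\Theta(f)$ by the Weyl integration
formula. By parabolic descent, this applies to a principal series of $\bG(F_v)$
and its base change.

\begin{lem}\label{lem:localBC}
Let $v$ be finite. Every $f$ supported in a small enough neighbourhood of $1$
in $\bG(F_v)$ is a transfer of a function $\tf$ with the following properties.
Let $\tPi$ be a unitary representation of $\tG(F_v)$ of finite length.
\begin{enumerate}
\item On a neighbourhood of $1$ depending on $\tPi$, the distribution
$f\mapsto\tr\tPi(\tf)$ is a linear combination of Fourier transforms of
nilpotent orbital integrals, transported by the exponential map.
\item If the underlying representation $\Pi$ has $\gen(\Pi)=1$, and $(f_n)$ is
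a Kostant sequence, then $|\tr\tPi(\tf_n)|=1$ for all large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
The centraliser of $\sigma$ is $\bG$, and the norm of $\exp(X/2)\sigma$ is
$\exp X$. Harish-Chandra descent at $\sigma$ \cite[\S3.1]{Lab99} gives an $\tf$,
supported near the conjugacy class of $\sigma$, whose orbital integral at
$\exp(X/2)\sigma$ is that of $f$ at $\exp X$. Then $f$ is a transfer of $\tf$,
and
\[ \tr\tPi(\tf)=\int\Theta_{\tPi}(\exp(X/2)\sigma)f(\exp X)\,dX. \]
Now (1) is the local expansion of $\Theta_{\tPi}$ at $\sigma$ \cite{Clo87}.

For large $n$, $\tr\tPi(\tf_n)$ is a fixed multiple of the coefficient of the
unique regular orbit in this expansion. By the twisted form of
\eqref{eq:Rodier} (\cite[Thm.~4.1]{Kon}, and \cite{Var17} in any residue
characteristic), it is a constant independent of $\tPi$ times the trace of
$\sigma$ on the Whittaker functionals of $\Pi$ for a $\sigma$-stable generic
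character. The base change of a principal series shows that this constant has
absolute value $1$. In (2) the Whittaker functionals form a line, on which
$\sigma$ acts by a scalar of absolute value $1$, because $\tPi$ is unitary.
\end{proof}

\section{Stabilisation of the trace formula}\label{sec:STF}

\subsection{The discrete part in regular weight}

Let $\bH$ be any quasi-split connected reductive group over $F$, unramified
outside $V$. Let $\varphi_\infty=(\varphi_v)_{v\mid\infty}$ be a family of
bounded discrete parameters of regular weight. We use it to fix the central
character on the connected split centre at infinity.

We consider the characters $\rho$ of $\prod_{v\mid\infty}\cS_v$, and when
$\bH=\bG$ we allow all coherent $\rho$. In the first case the real pure inner
forms come from $\bH_{\mathrm{sc}}$. The map
$H^1(F,\bH_{\mathrm{sc}})\to\prod_{v\mid\infty}H^1(F_v,\bH_{\mathrm{sc}})$ is
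bijective, so we again get a pure inner form $\bH_\rho$ over $F$, trivial at
the finite places, and a representation $\pi_\rho$.

For a family $c$ of Satake parameters outside $V$, let $X(\rho,c)$ be the
multiplicity space of $\pi_\rho\otimes\pi^V(c)$ in the discrete spectrum of
$\bH_\rho$, where $\pi^V(c)$ is the corresponding unramified representation.
It is a semisimple representation of $\bH(F_V)$, and the sum of the
$X(\rho,c)$ over all $c$ is admissible.

Let $f_\rho$ be a pseudo-coefficient of $\pi_\rho$. We use the refinement of
the discrete part of the trace formula by Satake parameters and infinitesimal
character recalled in \cite[\S4.1]{GT}. The infinitesimal character will always
be that of $\varphi_\infty$, and is omitted from the notation. Then
\begin{equation}\label{eq:disc}
I^{\bH_\rho}_{\disc,c}(f_\rho\otimes f)=\tr X(\rho,c)(f),
\qquad f\in C_c^\infty(\bH(F_V)).
\end{equation}
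Indeed, proper Levi subgroups do not contribute at a regular infinitesimal
character \cite[\S3]{Art89a}. A unitary representation with our infinitesimal
character is an $A_{\mathfrak q}(\lambda)$ \cite{SR}. The inequalities
$|\langle\alpha,\mu_v\rangle|\ge2$ force $\mathfrak q$ to be a Borel
subalgebra, so the representation is in the discrete series.

\subsection{Positivity of the stable terms}

Let $S^{\bH}(\varphi_\infty,c)$ be the linear form
$f\mapsto S^{\bH}_{\disc,c}(f_{\mathbf 1}\otimes f)$, where $\mathbf 1$ is the
trivial character. Consider the triples $i=(\fe,\varphi'_\infty,c')$ in which
\begin{itemize}
\item $\fe=(\bH',\cH,s,\xi)$ is one of the finitely many classes of elliptic
endoscopic data unramified outside $V$, with chosen bounded auxiliary data
$(\bH'_1,\xi_1)$;
\item $\varphi'_\infty$ is a family of discrete parameters for $\fe$ which maps
to $\varphi_\infty$;
\item $c'$ is a family of Satake parameters for $\fe$ which maps to $c$.
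\end{itemize}
Here parameters for $\fe$ take values in $\cH$, and are viewed as parameters
for $\bH'_1$ through $\xi_1$. If $\xi_1$ is ramified at a place outside $V$,
then the representation attached to $c'$ at that place is the twist of an
unramified one by a character, which changes nothing below. Note that
$\varphi'_\infty$ has regular weight. Put
$S_i=S^{\bH'_1}(\varphi'_\infty,c')$.

At each real place, conjugating $\varphi'_v$ to $\varphi_v$ carries $s$ to an
element of $S_v$. This defines $s_i\in\prod_v S_v$. For general $\bH$ one may
first have to multiply $s$ by a central element, which does not affect its
image in $\cS_v$. For $\bH=\bG$ we have $\ker^1(F,Z)=1$, and we choose $s$ to
commute with $\cH$.

The adelic transfer factor for $\bH_\rho$ is the product of the normalised
local ones \cite[\S4.4]{Kal18}, and the product of the Kottwitz signs of
$\bH_\rho$ is $1$. Shelstad's character identities \cite{She} compute the
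transfers of $f_\rho$. So \eqref{eq:disc} and the stable trace formula
\cite{Art03} give
\begin{equation}\label{eq:STF}
\tr X(\rho,c)(f)=\sum_i\iota(\fe)\,\rho(s_i)\,S_i(f^\fe).
\end{equation}
The constants $\iota(\fe)$ are positive and independent of $\rho$. The only
term with $s$ central is $S^{\bH}(\varphi_\infty,c)(f)$.

\begin{lem}\label{lem:average}
For every $\rho$ as above,
\begin{equation}\label{eq:average}
S^{\bH}(\varphi_\infty,c)=\frac1{|\cS_{v_0}|}
\sum_{\varepsilon\in\cS_{v_0}^\vee}\tr X(\rho\varepsilon,c).
\end{equation}
If $(f_n)$ is a Kostant sequence on $\bH(F_V)$, there is an $n_0$ such that
$S_i(f_n^\fe)\ge0$ for all $n\ge n_0$, all $c$ and all $i$.
\end{lem}

\begin{proof}
Average \eqref{eq:STF} over the characters $\rho\varepsilon$. A term survives
only if $s_i$ has trivial image in $\cS_{v_0}$. Since $\varphi_{v_0}$ is
discrete, this means that $s$ is central, and \eqref{eq:average} follows. Now
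apply \eqref{eq:average} to each of the finitely many groups $\bH'_1$, and use
Lemmas~\ref{lem:transfer} and~\ref{lem:Kostant}(1).
\end{proof}

\subsection{A lower bound}

Write $c(\psi)$ for the family of Satake parameters of a parameter $\psi$.

\begin{prop}\label{prop:lower}
Let $\psi$ be a CM parameter of regular weight for $\bH$, and suppose that no
root of $\Hhat$ is trivial on $S_\psi$. Let $v_1$ be a finite place at which
$K$ and $\psi$ are unramified. Then there is a finite set $V_1$ not containing
$v_1$ such that for every $V\supset V_1$ and every Kostant sequence $(f_n)$ on
$\bH(F_V)$,
\[ \liminf_n S^{\bH}(\psi_\infty,c(\psi))(f_n)>0. \]
\end{prop}

\begin{proof}
We use induction on the number of roots. If $\bH$ is a torus, then $\psi$
defines an automorphic character \cite{Lan97}, and the claim follows from
Lemma~\ref{lem:Kostant}.

Otherwise $S_\psi$ contains a non-central element $s$. For any such $s$ put
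$\Hhat'=\Cent(s,\Hhat)^0$ and $\cH=\Hhat'\psi(W_F)$. This defines an endoscopic
datum $\fe$. It is elliptic because $\psi(w)$ inverts $\That/Z(\Hhat)$ for
$w\notin W_K$. The group $\bH'$ splits over $K$, and we choose a $z$-extension
$\bH'_1$ which also splits over $K$.

The datum is unramified at $v_1$, and we can choose $\xi_1$ to be unramified
there. Indeed, let $\mathbf D$ be the cocentre of $\bH'_1$. Any $\xi_1$ differs
at $v_1$ from an unramified embedding by a character of $\mathbf D(F_{v_1})$.
The restriction of this character to the maximal compact subgroup extends to a
unitary automorphic character of $\mathbf D$, by whose inverse we may twist.

Now $\psi'=\xi_1\circ\psi$ is a CM parameter of regular weight for $\bH'_1$,
unramified at $v_1$, and $S_{\psi'}\supset S_\psi$. The inductive hypothesis
applies to it. Enlarge the resulting set $V_1$ so that it contains the places
where $K$ or $\psi$ is ramified. Take $\rho=\mathbf 1$ in \eqref{eq:STF}. By
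Lemma~\ref{lem:average} all terms are non-negative for large $n$, and
\[ |\cS_{v_0}|\,S^{\bH}(\psi_\infty,c(\psi))(f_n)
\ge\tr X(\mathbf 1,c(\psi))(f_n)
\ge\iota(\fe)\,S^{\bH'_1}(\psi'_\infty,c(\psi'))(f_n^\fe). \]
The lower limit of the right-hand side is positive.
\end{proof}

\begin{rem}\label{rem:lower}
The hypothesis holds for $(\bG,\varphi)$. For each root $\alpha$ there is a
root $\beta$ with $\langle\alpha,\beta^\vee\rangle=-1$, and then $\alpha$ is
non-trivial on $\beta^\vee(-1)\in\That[2]$. The element $s$ in the proof was
arbitrary. So for large $V$ and for each $s\in S_\varphi$, the sum
\eqref{eq:STF} for $c=c(\varphi)$ has a term $i$ with
$\liminf_nS_i(f_n^\fe)>0$, for which $s_i$ is the diagonal image of $s$ modulo
$Z^\Gamma$.
\end{rem}

\section{Cusp forms with toral Satake parameters}\label{sec:toral}

In this section all groups are over $K$. A prime $\fp$ of $K$ has
\emph{degree one} if $K_\fp=\Q_p$ for some $p$.

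\subsection{Hecke characters}

Call a Hecke character $\eta$ of $K$ \emph{angular} if at each Archimedean place
$w$ it has the form $z\mapsto(z/|z|)^{k_w}$ with $k_w\in\Z$.

\begin{lem}\label{lem:angular}
Let $\eta$ be angular, and unramified at a prime $\fp$ of degree one. If
$\eta(\fp)$ is a root of unity, then $k_w=0$ for all $w$.
\end{lem}

\begin{proof}
Let $a$ generate a positive power of $\fp$, and let
$\iota_w:K\to\overline\Q\subset\C$ define $w$. The hypothesis implies that
$\prod_w(\iota_w(a)/\overline{\iota_w(a)})^{k_w}$ is a root of unity. Given $w$,
choose a valuation of $\overline\Q$ which induces $\fp$ through $\iota_w$. As
$\fp$ has degree one, it does not induce $\fp$ through any other embedding. So
the valuation of the product is a non-zero multiple of $k_w$.
\end{proof}

\subsection{Poles of Eisenstein series}

Let $\bE$ be the split group of type $E_8$, with split maximal torus $\bT$. All
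Levi subgroups below contain $\bT$. We recall two facts about a Levi subgroup
$\bM'$, a maximal Levi subgroup $\bM$ of $\bM'$, and a unitary cuspidal
representation $\tau$ of $\bM(\A_K)$, which need not be generic.

\begin{enumerate}[(a)]
\item Outside a large finite set $S$ of places, the standard intertwining
operator $M(s,\tau)$ acts on the spherical vector by
\[ \prod_{j\ge1}\frac{L^S(js,\tau,r_j)}{L^S(1+js,\tau,r_j)}, \]
where the $r_j$ are the graded pieces of the dual nilpotent radical
\cite{Lan71}. The local operators at $S$ do not vanish identically at any $s$.
So a pole of this product is a pole of $M(s,\tau)$.
\item If $M(s,\tau)$ has a pole at a real $s>0$, then the Weyl group of $\bM$
in $\bM'$ has a non-trivial element, and this element fixes $\tau$
\cite[IV.3.11--12]{MW95}. It acts by $-1$ on the cocharacters $\nu$ of
$Z(\bM)\cap\bM'_{\mathrm{der}}$. So $(\omega_\tau\circ\nu)^2=1$ for all such
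$\nu$, where $\omega_\tau$ is the central character.
\end{enumerate}

Let $\chi$ be an automorphic character of $\bT$ such that $\chi\circ\nu$ is
angular for all $\nu\in X_*(\bT)$. Fix an Archimedean place, and let $k(\nu)$ be
the exponent of $\chi\circ\nu$ there. Thus $k$ is a linear form on $X_*(\bT)$.

\begin{prop}\label{prop:toral}
Let $\bM\subset\bL\subsetneq\bE$ be Levi subgroups, and suppose that $k$ is
non-zero on every coroot of $\bL$. Let $\tau$ be a cuspidal representation of
$\bM(\A_K)$. Suppose that the Satake parameter of $\tau$ is bounded at almost
all primes, and is $\Lhat$-conjugate to that of $\chi$ at almost all primes of
degree one. Then $\bM=\bT$, and $\tau$ is conjugate to $\chi$ under the Weyl
group $W_\bL$.
\end{prop}

\begin{proof}
The boundedness hypothesis shows that $\tau$ is unitary. We use induction on
$\dim\bL$. If $\bL=\bT$, then $\tau$ and $\chi$ agree at a set of primes of
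density one, and so are equal.

Suppose that $\bL\ne\bT$, and choose simple roots for which $\bL$ is standard.
Since $\bL\ne\bE$, there is a simple root $\alpha$ outside $\bL$ which is not
orthogonal to $\bL$. Its fundamental weight $\omega$ is a character of $\bL$.
Let $R$ be the set of coroots congruent to $\alpha^\vee$ modulo the coroot
lattice of $\bL$. As $\bE$ is simply laced, $R$ is a single $W_\bL$-orbit, and
is the set of weights of a representation $r_R$ of $\Lhat$. It has more than
one element, and $\langle\omega,\nu\rangle=1$ for $\nu\in R$.

Since $k$ is regular for $\bL$, it attains its maximum on $R$ at a single
element $\nu_0$. Twist both $\chi$ and $\tau$ by
$(\chi\circ\nu_0)^{-1}\circ\omega$. This changes neither the hypotheses nor the
conclusion, and now
\begin{equation}\label{eq:extreme}
\chi\circ\nu_0=1,\qquad k(\nu)<0\quad\text{for }\nu\in R\smallsetminus\{\nu_0\}.
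\end{equation}
Up to an Euler product which converges absolutely for $\Re s>1/2$, the function
$L^S(s,\tau,r_R)$ equals $\prod_{\nu\in R}L^S(s,\chi\circ\nu)$. One of these
factors is $\zeta_K^S(s)$, and the others are finite and non-zero at $s=1$. So
$L^S(s,\tau,r_R)$ is unbounded as $s\to1^+$.

Partition $R$ according to the restriction of its elements to $Z(\Mhat)^0$.
This decomposes $r_R|_{\Mhat}$, so for one of the parts $R'$ the function
$L^S(s,\tau,r_{R'})$ is unbounded as $s\to1^+$. Let $\bM'$ be the smallest Levi
subgroup containing $\bM$ and having the elements of $R'$ as coroots. Then
$\bM$ is maximal in $\bM'$. If $s$ parametrises the twists by $|\omega|^s$,
then $r_{R'}$ is the representation $r_1$ of (a). All the other Euler products
in (a) converge absolutely near $s=1$, since the Satake parameters of $\tau$
are bounded. Hence $M(s,\tau)$ has a pole at $s=1$. By (b),
\[ (\omega_\tau\circ\nu')^2=1,\qquad\text{where }\nu'=\sum_{\nu\in R'}\nu. \]

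For almost every $\fp$ of degree one, there is a $w_\fp\in W_\bL$ such that the
Satake parameter of $\tau_\fp$ in $\Mhat$ is represented by that of
$w_\fp\chi$. Then
\[ (\chi\circ w_\fp^{-1}\nu')(\fp)=(\omega_\tau\circ\nu')(\fp)=\pm1, \]
and Lemma~\ref{lem:angular} gives $\sum_{\nu\in R'}k(w_\fp^{-1}\nu)=0$. By
\eqref{eq:extreme}, this forces $R'=\{\nu'\}$ and $w_\fp\nu_0=\nu'$.

Let $\bL_1\subsetneq\bL$ be the Levi subgroup whose roots are those orthogonal
to $\nu'$. It contains $\bM$, and its Weyl group is the stabiliser of $\nu'$ in
$W_\bL$. Choose $w\in W_\bL$ with $w\nu_0=\nu'$. Then
$w_\fp w^{-1}\in W_{\bL_1}$ for almost all $\fp$ of degree one, and the
inductive hypothesis applies to $(\bL_1,w\chi,\tau)$.
\end{proof}

We return to $\bG$ and $\varphi$. The restriction $\varphi|_{W_K}$ corresponds
to an automorphic character $\chi$ of a split maximal torus $\bT_\bG$ of
$\bG_K$. At the place above a real $v$ it is given by $(z/\bar z)^{\mu_v}$. So
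it is angular on every cocharacter, and its stabiliser in $W$ is trivial.

\begin{cor}\label{cor:toral}
Let $\bL\supset\bT_\bG$ be a Levi subgroup of $\bG_K$, possibly $\bG_K$ itself.
Let $\pi$ be a discrete automorphic representation of $\bL(\A_K)$ whose Satake
parameters are $\Ghat$-conjugate to those of $\chi$ at almost all primes. Then
$\bL=\bT_\bG$ and $\pi\in W\chi$.
\end{cor}

\begin{proof}
The group $\bG_K$ is the quotient of a proper Levi subgroup of $\bE$ by its
centre, which is a split torus. Pull back $\chi$ and the cuspidal support of
$\pi$, and apply Proposition~\ref{prop:toral}. We find that the cuspidal support
of $\pi$ is an element of $W\chi$, and in particular is unitary. If
$\bL\ne\bT_\bG$, this contradicts Langlands' criterion for square integrability
\cite[I.4.11]{MW95}.
\end{proof}

\section{Base change}\label{sec:BC}

\subsection{The twisted trace formula}

The dual group of $\Res_{K/F}\bG$ is $\Ghat\times\Ghat$, and the automorphism
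$\widehat\sigma$ dual to $\sigma$ exchanges the factors. Let $\fe_0$ be the
endoscopic datum for $\tG$ defined by $\widehat\sigma$. Its endoscopic group is
$\bG$, and the corresponding transfer is base change.

\begin{lem}\label{lem:data}
A global endoscopic datum for $\tG$ which is equivalent to $\fe_0$ at a real
place is equivalent to $\fe_0$. Moreover $\iota(\fe_0)=|Z^\Gamma|^{-1}$.
\end{lem}

\begin{proof}
Let the datum be given by $\tilde s$ and $\cH$. Since $\ker^1(K,Z)=1$, we can
multiply $\tilde s$ by a central element so that it commutes with $\cH$. The
centraliser of $\tilde s$ in the simply connected group $\Ghat\times\Ghat$ is
connected. So $\cH$ is the full centraliser of $\tilde s$ in the $L$-group. It
is therefore the preimage of a subgroup of
$(\Ghat\times\Ghat)\rtimes\Gal(K/F)$. The decomposition group of a real place
is all of $\Gal(K/F)$, so a local equivalence at that place is a global one.

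The general formula for $\iota$, recalled in \cite[\S4.3]{GT}, reads
\[ \iota(\fe_0)=\frac{\tau(\bG_K)}{\tau(\bG)\,|\pi_0(\Aut(\fe_0))|}. \]
The Tamagawa numbers are $\tau(\bG_K)=|Z|$ and $\tau(\bG)=|Z^\Gamma|$. The
normaliser of the diagonal copy of $\Ghat$ is $(Z\times Z)\Ghat$. An element of
$W_F\smallsetminus W_K$ acts on $Z\times Z$ by
$(z_1,z_2)\mapsto(z_2^{-1},z_1^{-1})$, and hence trivially modulo the diagonal.
So the whole normaliser preserves the datum, and $|\pi_0(\Aut(\fe_0))|=|Z|$.
\end{proof}

Let $v$ be real, and let $\Pi_v$ be the irreducible principal series of
$\bG(K_v)$ induced from $\chi_v$. By \cite{Clo82}, it has a unitary extension
$\tPi_v$ whose character is the composite of the stable character of
$\varphi_v$ with the norm. The same holds for every discrete parameter, and
distinct discrete parameters have distinct base changes. So a twisted
pseudo-coefficient of $\tPi_v$ \cite{Lab91} has as base change transfer a
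pseudo-coefficient of the generic member of the packet of $\varphi_v$.

The space of cuspidal functions on $\tG(F_v)$, modulo those with vanishing
orbital integrals, is a direct sum indexed by the elliptic endoscopic data, the
projections being given by transfer \cite[I.4.11--12, IV.3.5]{MW16}. Let $\tf_v$
be the component of the twisted pseudo-coefficient indexed by $\fe_0$. Its base
change transfer is unchanged, so $\tr\tPi_v(\tf_v)=1$, and its other transfers
vanish. Put $\tf_\infty=\otimes_{v\mid\infty}\tf_v$.

\subsection{The comparison}

Let $V\supset V_0$. Let $C_V$ be the set of families of Satake parameters for
$\bG$ outside $V$ whose base change is the family $c(\chi)$ defined by $\chi$.
For coherent $\rho$ put
\[ X_V(\rho)=\bigoplus_{c\in C_V}X(\rho,c),\qquad
Y_V=\bigoplus_{\varepsilon\in\cS_{v_0}^\vee}X_V(\rho\varepsilon). \]
These are semisimple admissible representations of $\bG(F_V)$. By
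\eqref{eq:average}, the isomorphism class of $Y_V$, with its grading by $C_V$,
does not depend on $\rho$. Every constituent of $\cX(\rho)$ contributes to
$X_V(\rho)$ for large $V$.

\begin{prop}\label{prop:BC}
For $\chi'\in W\chi$, the principal series of $\bG(K\otimes_FF_V)$ induced from
$\chi'$ has a unitary extension $\tPi_V(\chi')$ to $\tG(F_V)$, which is a
tensor product of local extensions, such that
\begin{equation}\label{eq:BC}
\tr Y_V(f)=\frac1{|W|}\sum_{\chi'\in W\chi}\tr\tPi_V(\chi')(\tf)
\end{equation}
whenever $f$ is a transfer of $\tf$. For $v\notin V$, the extension
$\tPi_V(\chi')$ is obtained from $\tPi_{V\cup\{v\}}(\chi')$ by taking the
vectors which are spherical at $v$.
\end{prop}

\begin{proof}
We compute $I^{\tG}_{\disc,c(\chi)}(\tf_\infty\otimes\tf)$ in two ways. In the
stabilisation \cite[X.8.1]{MW16}, only $\fe_0$ contributes, by
Lemma~\ref{lem:data} and the choice of $\tf_\infty$. The local normalisations of
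transfer in \cite{MW16} differ from those of Section~\ref{subsec:localBC} by a
fixed power of $|2|_v$, which disappears by the product formula. Using
\eqref{eq:average} and $|\cS_{v_0}|=2^r/|Z^\Gamma|$, we get
\[ I^{\tG}_{\disc,c(\chi)}(\tf_\infty\otimes\tf)
=\frac1{|Z^\Gamma|}\sum_{c\in C_V}S^{\bG}(\varphi_\infty,c)(f)
=2^{-r}\tr Y_V(f). \]

On the other hand, by definition \cite[\S4.1]{GT}, this is a sum over classes of
Levi subgroups $\bL$, regular twisted Weyl elements $\tilde w$, and discrete
representations of $\bL$ fixed by $\tilde w$. The coefficient of a term is
\[ |W(\bL,\bG_K)|^{-1}\,|\det(\tilde w-1\mid\mathfrak a_\bL)|^{-1}. \]
By Corollary~\ref{cor:toral}, only $\bL=\bT_\bG$ and the $|W|$ characters
$\chi'\in W\chi$ occur.

The coset $W\sigma$ contains an element $\tilde w$ which acts on
$\bT_\bG(\A_K)=X_*(\bT_\bG)\otimes\A_K^\times$ by $(-1)\otimes\sigma$. As
$\varphi$ is a CM parameter, $\tilde w$ fixes every $\chi'$. No other element
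of $W\sigma$ does, because $\chi'$ has trivial stabiliser in $W$. So each
$\chi'$ contributes one term, with coefficient $|W|^{-1}2^{-r}$.

This term is the trace of $\tf_\infty\otimes\tf$ on the vectors spherical
outside $V$ in the adelic principal series induced from $\chi'$, extended to
$\tG(\A_F)$ by a unitary intertwining operator. That operator is a tensor
product of local ones. The real places and the places outside $V$ contribute a
scalar of absolute value $1$, which we absorb into $\tPi_V(\chi')$.
\end{proof}

\subsection{An upper bound}

We write $e_J$ for the idempotent attached to a compact open subgroup $J$. By
Lemma~\ref{lem:localBC}, $e_J$ is a transfer if $J$ is small enough.

\begin{prop}\label{prop:upper}
Let $V\supset V_0$.
\begin{enumerate}
\item $Y_V$ has finite length, and $\gen(Y_V)\le1$.
\item Every constituent of $\cX(\rho)$ is unramified outside $V$, with Satake
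parameters in $C_V$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{eq:BC} and Lemma~\ref{lem:localBC}(1), there is a neighbourhood
$\prod_{v\in V}U_v$ of $1$ on which $\tr Y_V$ is a linear combination of Fourier
transforms of nilpotent orbital integrals.

Suppose that a constituent $\otimes_v\pi_v$ of $Y_V$ has very large depth $d$
at a place $v$. By \cite{MP}, $\pi_v$ contains a character of
$\bG(F_v)_{x,d}/\bG(F_v)_{x,d+}$ given by a coset in the dual of the Lie
algebra which contains no nilpotent element. We can take $x$ in a fixed closed
alcove. As $d$ is large, $\bG(F_v)_{x,d}\subset U_v$, and the exponential map
induces the Moy--Prasad isomorphism. Let $f_v$ be the idempotent of this
character. At the other places $v'\in V$ take $e_{J_{v'}}$, with
$J_{v'}\subset U_{v'}$ so small that $\pi_{v'}^{J_{v'}}\ne0$. The trace of the
product on $Y_V$ is positive. But every nilpotent orbital integral vanishes on
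the Fourier transform of $f_v\circ\exp$, which is a contradiction.

So the depths of the constituents are bounded, and they all have non-zero
vectors fixed by a single compact open subgroup. Since $Y_V$ is admissible, it
has finite length. Now apply \eqref{eq:BC} to a Kostant sequence. A principal
series has exactly one generic constituent, so
Lemmas~\ref{lem:Kostant}(2) and~\ref{lem:localBC}(2) show that $\gen(Y_V)$ is
an average of numbers of absolute value $1$.

(2) It is enough to show that no new automorphic representation appears when a
place $v$ is added to $V$. Let $\pi_v$ be the unramified principal series with
parameter $\varphi_v$. The principal series induced from $\chi'_v$ is
irreducible, and is the base change of $\pi_v$. Its extension to $\tG(F_v)$ is
thus unique up to a scalar. Proposition~\ref{prop:BC} gives
\[ \tr Y_{V\cup\{v\}}(f\otimes f_v)=\tr Y_V(f)\,\tr\pi_v(f_v) \]
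whenever $f$ and $f_v$ are transfers. Hence for all small $J$ and $J'$,
\[ \dim Y_{V\cup\{v\}}^{J\times J'}=\dim Y_V^J\cdot\dim\pi_v^{J'}. \]
A representation which contributes to $Y_V$ has a bounded Satake parameter at
$v$. Its component at $v$ is therefore a full unramified principal series,
whose $J'$-invariants have dimension $\dim\pi_v^{J'}$. So these representations
account for all of $Y_{V\cup\{v\}}^{J\times J'}$. Let $J$ and $J'$ shrink.
\end{proof}

\section{Multiplicity formula}\label{sec:mult}

\subsection{Generic members}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:upper} with $V=V_0$.

Let $m(\rho)$ be the number of constituents of $\cX(\rho)$ which are generic at
all finite places, counted with multiplicity. By
Proposition~\ref{prop:upper}(2), the components outside $V_0$ are full unitary
principal series, and so are generic. Thus $m(\rho)=\gen(X_V(\rho))$ for every
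$V\supset V_0$, and
\begin{equation}\label{eq:fibre}
\sum_{\varepsilon\in\cS_{v_0}^\vee}m(\rho\varepsilon)=\gen(Y_V)\le1,
\end{equation}
the sum being independent of $\rho$.

Let $D$ be the quotient of $\prod_{v\mid\infty}S_v$ by the diagonal image of
$Z^\Gamma$, so that the coherent characters form the group $D^\vee$. Take $V$
as large as in Remark~\ref{rem:lower}, and let $(f_n)$ be a Kostant sequence on
$\bG(F_V)$. Sum \eqref{eq:STF} over $c\in C_V$, and group the terms according
to the image of $s_i$ in $D$. For large $n$ we obtain
\[ m(\rho)=\tr X_V(\rho)(f_n)=\sum_{x\in D}A(x)\rho(x)
\qquad\text{for all }\rho\in D^\vee. \]
By Fourier inversion, the coefficients $A(x)$ do not depend on $n$. They are
non-negative by Lemma~\ref{lem:average}. By Remark~\ref{rem:lower}, $A(x)>0$ if
$x$ is in the image of $S_\varphi$.

In particular $m(\mathbf 1)=\sum_xA(x)$ is positive. It is an integer, so
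\eqref{eq:fibre} gives
\[ \sum_{x\in D}A(x)=1,\qquad\gen(Y_V)=1. \]
Suppose that $m(\rho)\ne0$. Then $\sum_xA(x)\rho(x)=1$, so $\rho(x)=1$ whenever
$A(x)>0$. In particular $\rho|_{S_\varphi}=1$.

Conversely, suppose that $\rho|_{S_\varphi}=1$. By \eqref{eq:fibre} we have
$m(\rho\varepsilon)=1$ for some $\varepsilon\in\cS_{v_0}^\vee$. By what we have
just shown, $\varepsilon$ is trivial on $S_\varphi=S_{v_0}$. So $\varepsilon=1$
and $m(\rho)=1$.

Let $\pi_f(\varphi)$ be the representation of $\bG(\A_{F,f})$ given by the
unique generic constituent of $Y_V$ and its family of Satake parameters. Since
the graded representation $Y_V$ does not depend on $\rho$, this is the only
generic constituent of any $\cX(\rho)$.

It remains to find its parameter at a finite place $v_1\notin V_0$. Apply
Proposition~\ref{prop:lower} to $(\bG,\varphi)$ and $v_1$, and now take
$V=V_0\cup V_1$, which does not contain $v_1$. By \eqref{eq:average} and
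Lemma~\ref{lem:Kostant}(2), the part of $Y_V$ indexed by $c(\varphi)$ has a
generic constituent. It must come from $\pi_f(\varphi)$, which therefore has
parameter $\varphi_{v_1}$ at $v_1$.
\end{proof}

\subsection{The near equivalence class}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Take $V=V_0$, and put $\pi_V=\otimes_{v\in V}\pi_v$. All places of $V$ split in
$K$, so every function on $\bG(F_V)$ is a transfer. The representation
underlying $\tPi_V(\chi')$ is $\pi_V\otimes\pi_V$, which is irreducible. So
$\sigma$ acts by exchanging the two factors, up to a scalar. By \eqref{eq:BC},
$\tr Y_V$ is a multiple of $\tr\pi_V$. Both representations have one generic
constituent, so $Y_V\simeq\pi_V$.

By Proposition~\ref{prop:upper}(2), every constituent of $\cX(\rho)$ is
therefore generic at all finite places, with component $\pi_v$ at $v\in V_0$.
The result now follows from Theorem~\ref{thm:main}(2).
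\end{proof}

\end{document}
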